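\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ini}{in}

\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fb}{{\mathfrak{b}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fn}{{\mathfrak{n}}}
\newcommand{\fp}{{\mathfrak{p}}}
\newcommand{\fq}{{\mathfrak{q}}}
\newcommand{\q}{{\mathsf{Q}}}
\newcommand{\s}{{\mathsf{S}}}
\newcommand{\ev}{{\varepsilon}}

\title{Coinduction and primary decomposition for symmetric ideals}
\author{Claude}
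\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be the polynomial ring in a $c\times\infty$ matrix of variables over a Noetherian ring, with the infinite symmetric group permuting the columns. We classify the equivariant prime ideals of $R$ and determine their containments; this was known for one row over $\mathbb{C}$. By coinducing injective modules from stabilizers, we then prove the Artin--Rees property and the Lasker--Noether theorem for symmetric ideals and modules, in every characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Conventions}
Unless stated otherwise, $k$ is a commutative Noetherian ring. Fix $c\geqslant 1$, let $\Omega=\{1,2,\ldots\}$, and put
\[
B=k[x_1,\ldots,x_c],\qquad R=k[x_{a,i}\mid 1\leqslant a\leqslant c,\ i\in\Omega].
\]
We call $i$ the \emph{column} of $x_{a,i}$. For $b\in B$, we put $b(i)=b(x_{1,i},\ldots,x_{c,i})$. For $W\subset\Omega$, we write $R(W)$ for the subalgebra generated by the variables with column in $W$. For a $k$-algebra $\Lambda$, we put $B_\Lambda=\Lambda\otimes_kB$ and $R_\Lambda=\Lambda\otimes_kR$.

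The group $G$ of finitary permutations of $\Omega$ acts on $R$ by permuting columns. The letter $U$ always denotes a finite subset of $\Omega$, and $G_U$ its pointwise stabilizer. A \emph{$U$-module} is an $R$-module with a semilinear action of $G_U$ in which each element is fixed by $G_W$ for some finite $W\supset U$. A \emph{$U$-ideal} is a $G_U$-stable ideal. When $U=\emptyset$, we speak of \emph{symmetric} modules and ideals. Submodules, homomorphisms, finite generation and injectivity are understood equivariantly. A module is \emph{$\fa$-torsion} if each of its elements is killed by a power of the ideal $\fa$.

\subsection{Main results}
A proper symmetric ideal $\fp$ is \emph{$G$-prime} if, for symmetric ideals $\fa$ and $\fb$, the inclusion $\fa\fb\subset\fp$ forces $\fa\subset\fp$ or $\fb\subset\fp$. Such an ideal need not be radical. Symmetric ideals satisfy the ascending chain condition, by a theorem of Cohen \cite{Cohen}. The next two questions of commutative algebra are then to describe the $G$-primes, and to decide whether symmetric ideals have primary decompositions. Nagpal and Snowden \cite{NS-ideals} answered the first for $c=1$ and $k=\mathbb{C}$. We answer both for all $c$ and $k$.

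\begin{definition}
A \emph{configuration} is a triple $z=(K,J,p)$, where $K$ is a $k$-algebra which is a field, $J$ is a proper ideal of $B_K$, and $p:U\to K^c$ is a map. The elements of $U$ are the \emph{marks} of $z$. We call $z$ \emph{irredundant} if no $p(u)$ lies in the zero set $Z(J)$. Two configurations are \emph{equivalent} if they become equal after passing to a common extension field and relabeling the marks.
\end{definition}

Put $A=B_K/J$, and let $A^{\otimes W}$ be the tensor product over $K$ of copies of $A$ indexed by $W$. There is a surjection
\[
\ev_z:R_K\longrightarrow A^{\otimes(\Omega\setminus U)}
\]
which evaluates each column $u\in U$ at $p(u)$ and reduces every other column modulo $J$. Define
\[
\fm_z=\Ker\ev_z,\qquad \fq_z=\{f\in R\mid \ev_z(f)=0\},\qquad \fp_z=\bigcap_{\sigma\in G}\sigma\fq_z.
\]

\begin{theorem}\label{classification}
The assignment $z\mapsto\fp_z$ is a bijection from the equivalence classes of irredundant configurations to the $G$-prime ideals of $R$.
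\end{theorem}

Thus a $G$-prime is a nonempty closed subscheme of affine $c$-space over a field, together with a finite multiset of points outside it. Containments are described by flat limits.

\begin{definition}\label{def specialization}
Let $z=(K,J,p)$ and $z'=(K',J',p')$ be configurations with marks $U$ and $U'$. We say that $z'$ is a \emph{specialization} of $z$ if, after extending $K$ and $K'$, there are a valuation ring $O$ of $K$ containing the image of $k$ and a $k$-algebra homomorphism $\rho:O\to K'$ with the following two properties. Here $J_0$ is the ideal of $B_{K'}$ generated by $\rho(J\cap B_O)$.

(a) One has $J_0\subset J'$.

(b) There is an injection $\pi:\{u\in U'\mid p'(u)\notin Z(J_0)\}\to U$ such that $p(\pi u)\in O^c$ and $\rho(p(\pi u))=p'(u)$ for each $u$ in its domain.
\end{definition}

\begin{theorem}\label{containment}
Suppose that $z$ and $z'$ are configurations. Then $\fp_z\subset\fp_{z'}$ if and only if $z'$ is a specialization of $z$.
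\end{theorem}

\begin{remark}
Suppose that $k$ is a field. For $c=1$ and $K$ algebraically closed, $J$ is zero or is generated by a product $\prod_\alpha(x_1-t_\alpha)^{e_\alpha}$. When $k=\mathbb{C}$, this gives the primes of \cite{NS-ideals}. In characteristic $\ell>0$, the list includes the inseparable example $J=(x_1^\ell-t)$ over $k(t)$. For $c=2$, take no marks and $J=(x_1^2,\,x_2-tx_1)$, where $t$ is an element of $k$ or a transcendental. These give distinct $G$-primes, each having as its radical the ideal of all variables. The parameter $t$ is therefore invisible on the underlying reduced varieties.
\end{remark}

Restriction from $G$ to $G_U$ is a functor $\s_U$ from symmetric modules to $U$-modules. It plays the role of the shift functor for FI-modules, and it has a right adjoint $\q_U$, the coinduction functor. We call a nonzero symmetric module \emph{prime} if all its nonzero submodules have the same annihilator.

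\begin{theorem}\label{embedding}
Suppose that $T$ is a finitely generated prime symmetric module with annihilator $\fp$. Then there are a configuration $z=(K,J,p)$, with marks $U$ and $\fp_z=\fp$, and a $U$-module $V$ over $R_K$ with $\fm_zV=0$, such that $T$ embeds in $\q_U(V)$.
\end{theorem}

We prove Theorems \ref{classification}, \ref{containment} and \ref{embedding} in Section \ref{main proofs}.

\subsection{Applications}
The classical proof of the Artin--Rees lemma uses the Rees algebra. If the generators of a symmetric ideal involve several columns, Cohen's theorem does not apply to its Rees algebra. The coinduction functor gets around this difficulty as follows.

Apart from the marks, each generator of $\fm_z$ involves only one column. So the classical proof works for $\fm_z$, and it shows that the injective hull of the module $V$ in Theorem \ref{embedding} is $\fm_z$-torsion. Since $\s_U$ is exact, $\q_U$ preserves injectives. Coinducing the injective hull of $V$ therefore gives a $\fp$-torsion injective module containing $T$.

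The \emph{associated primes} of a symmetric module are the annihilators of its prime submodules.

\begin{theorem}\label{injectives}
(i) An indecomposable injective symmetric module has exactly one associated prime $\fp$, and it is $\fp$-torsion.

(ii) Suppose that $\fa$ is a symmetric ideal. Then the injective hull of an $\fa$-torsion symmetric module is $\fa$-torsion.
\end{theorem}

\begin{corollary}[Artin--Rees property]\label{artin rees}
Suppose that $\fa$ is a symmetric ideal and $N$ is a submodule of a finitely generated symmetric module $M$. Then for each $n$ there exists $n'$ such that $\fa^{n'}M\cap N\subset\fa^nN$.
\end{corollary}

A proper submodule $N$ of $M$ is \emph{primary} if every symmetric ideal which kills a nonzero submodule of $M/N$ has a power which kills $M/N$. In this case $M/N$ has exactly one associated prime, which we call the prime of $N$.

\begin{corollary}[Primary decomposition]\label{lasker}
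Suppose that $M$ is a finitely generated symmetric module. Then every proper submodule $N$ of $M$ is a finite intersection of primary submodules. If no term of the intersection can be omitted, then the primes of the terms are exactly the associated primes of $M/N$. In particular, every proper symmetric ideal of $R$ has a primary decomposition.
\end{corollary}

Finite subschemes suffice to detect nilpotence, in the following sense.

\begin{corollary}[Nullstellensatz]\label{nullstellensatz}
Suppose that $k$ is an algebraically closed field, and $\fa$ and $\fb$ are symmetric ideals. Then $\fa$ contains a power of $\fb$ if and only if $\fb\subset\fp_z$ for every configuration $z=(k,J,p)$ such that $\dim_kB/J<\infty$ and $\fa\subset\fp_z$.
\end{corollary}

These four results are proved in Section \ref{applications}. We do not know whether one can take $n'-n$ bounded in Corollary \ref{artin rees}. We also do not list the indecomposable injectives that belong to a given $G$-prime.

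\subsection{Bibliographical remarks}
The method comes from Gan and Li \cite{GL}. They observed that a shift of a nonzero torsion-free FI-module contains the free module generated in degree $0$. In characteristic $0$ that module is injective, and they used the right adjoint of the shift to carry this injectivity back, obtaining embeddings into injective modules. Proposition \ref{shift} is our analogue of their observation, and the proofs of Theorems \ref{embedding} and \ref{injectives} follow their use of the adjunction.

Cohen's theorem was rediscovered in \cite{AH} and \cite{HS}, and extended to modules by Nagel and R\"omer \cite{NR}. For one row, Nagpal and Snowden classified the symmetric subvarieties in \cite{NS-varieties}, and the $G$-primes over $\mathbb{C}$, with their containments, in \cite{NS-ideals}. The latter is the work closest to ours. Nagpal, Snowden and Yu studied semilinear representations over the fraction field in \cite{NSY-semilinear} (see also Rovinsky \cite{Rovinsky}), and symmetric modules over $k[x_i]/(x_i^{s+1})$ in \cite{NSY-nilpotent}.

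For several rows, Kummer and Riener \cite{KR} characterized the symmetric ideals that are prime in the ordinary sense. Draisma, Eggermont and Farooq \cite{DEF} described the irreducible components of symmetric varieties by shifting and localizing. Both works concern reduced schemes. As far as we know, the $G$-primes had not been classified for $c\geqslant2$ or in positive characteristic, and Corollaries \ref{artin rees} and \ref{lasker} were open even for $c=1$. For $\mathrm{GL}$-equivariant modules, the link between the Artin--Rees property and injectives is used by Sam and Snowden \cite{SS} and by Ganapathy \cite{Ganapathy}.

Section \ref{integral section} adapts two classical arguments. The field $K$ is an equivariant form of Martindale's extended centroid, and Proposition \ref{existence} is modeled on his linear independence theorem \cite{Martindale}. The valuation ring in Proposition \ref{valuation} is found as in Chevalley's theorem on extension of places.

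\section{Preliminaries}

\subsection{Noetherianity}
We use the following theorem of Nagel and R\"omer \cite{NR}: over a Noetherian ring $k$, every finitely generated FI-module over the FI-algebra $n\mapsto R(\{1,\ldots,n\})$ is Noetherian.

\begin{lemma}\label{noetherian}
Every finitely generated $U$-module is Noetherian.
\end{lemma}

\begin{proof}
Replacing $k$ by $R(U)$ and $\Omega$ by $\Omega\setminus U$, we may assume that $U=\emptyset$. Let $M$ have generators $v_j$, with $v_j$ fixed by $G_{W_j}$. Let $M_n$ be the span over $R(\{1,\ldots,n\})$ of the elements $\sigma v_j$ with $\sigma W_j\subset\{1,\ldots,n\}$. The $M_n$ form a finitely generated FI-module with union $M$. A submodule $N$ of $M$ is determined by the FI-submodule $n\mapsto N\cap M_n$.
\end{proof}

Thus $U$-modules form a locally Noetherian Grothendieck category. In such a category injective hulls exist, and each injective object is a direct sum of indecomposable ones \cite{Gabriel}.

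\begin{lemma}\label{associated}
Every nonzero symmetric module has a finitely generated prime submodule. The annihilator of a prime module is $G$-prime.
\end{lemma}

\begin{proof}
A nonzero finitely generated submodule whose annihilator is maximal among those of nonzero submodules is prime. Let $T$ be prime with annihilator $\fp$. If $\fa\fb\subset\fp$ and $\fb\not\subset\fp$, then $\fa$ kills $\fb T\neq0$, so $\fa\subset\fp$.
\end{proof}

\subsection{Integral ideals}
In this subsection $k$ may be any commutative ring. When $U$ is fixed, a \emph{translate} is an image under an element of $G_U$. Two elements of $R$ are \emph{$U$-disjoint} if no column outside $U$ occurs in both. Given $f,g\in R$, some translate of $g$ is $U$-disjoint from $f$.

\begin{definition}
A proper $U$-ideal $\fq$ is \emph{integral} if $fg\notin\fq$ whenever $f,g\notin\fq$ are $U$-disjoint.
\end{definition}

If an integral $U$-ideal contains a product of $U$-ideals, then it contains one of the factors. Hence $\bigcap_{\sigma\in G}\sigma\fq$, the largest symmetric ideal contained in $\fq$, is $G$-prime.

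\begin{lemma}\label{configurations}
Suppose that $z=(K,J,p)$ is a configuration with marks $U$.

(i) The $U$-ideal $\fq_z$ is integral, and $\fp_z$ is $G$-prime. The ideal $\fp_z$ depends only on the equivalence class of $z$.

(ii) If $y$ is obtained from $z$ by deleting some marks, then $\fp_z\subset\fp_y$. Equality holds if $p$ sends the deleted marks into $Z(J)$.
\end{lemma}

\begin{proof}
(i) For $U$-disjoint $f$ and $g$, the element $\ev_z(fg)$ is the tensor product of the vectors $\ev_z(f)$ and $\ev_z(g)$ over the field $K$. So $\fq_z$ is integral. Extending $K$ does not change $\fq_z$, and relabeling the marks replaces it by some $\sigma\fq_z$.

(ii) Let $U_1$ be the set of marks of $y$, and let $f\in\fp_z$. Choose $\tau\in G_{U_1}$ such that $\tau f$ involves no column of $U\setminus U_1$. Then $\ev_y(\tau f)=\ev_z(\tau f)=0$, so $f\in\fq_y$. Hence $\fp_z\subset\fp_y$. Under the last hypothesis one also has $\fm_y\subset\fm_z$.
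\end{proof}

\section{Restriction and coinduction}

\subsection{The coinduction functor}
Let $N$ be a $U$-module. On the set of functions $\varphi:G\to N$ satisfying $\varphi(hg)=h\varphi(g)$ for all $h\in G_U$, define actions of $G$ and $R$ by
\[
(\sigma\varphi)(g)=\varphi(g\sigma),\qquad (f\varphi)(g)=g(f)\,\varphi(g).
\]

\begin{definition}
The symmetric module $\q_U(N)$ consists of those $\varphi$ which are fixed by $G_W$ for some finite $W$.
\end{definition}

\begin{lemma}\label{coinduction}
(i) The functor $\q_U$ is right adjoint to $\s_U$. The adjoint $M\to\q_U(N)$ of a homomorphism $\theta:\s_U(M)\to N$ has as its kernel the largest symmetric submodule of $M$ contained in $\Ker\theta$.

(ii) The functor $\q_U$ preserves monomorphisms and injective objects.

(iii) The functor $\s_U$ preserves finite generation.

(iv) If $\fa$ is a symmetric ideal and $N$ is $\fa$-torsion, then $\q_U(N)$ is $\fa$-torsion.
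\end{lemma}

\begin{proof}
The adjoint of $\theta$ sends $v$ to the function $g\mapsto\theta(gv)$. One recovers $\theta$ by evaluating at $1\in G$. This gives (i), and (ii) follows because $\s_U$ is exact.

For finite $W$, the double coset $G_UgG_W$ is determined by the restriction of $g$ to $W\cap g^{-1}U$. So there are finitely many such double cosets, which gives (iii). It also shows that the values of any $\varphi\in\q_U(N)$ lie in finitely many $G_U$-orbits. In the situation of (iv), one power $\fa^n$ therefore kills all these values, and $\fa^n\varphi=0$.
\end{proof}

\subsection{A cyclic submodule of a restriction}
Order the variables $x_{a,i}$ first by $i$ and then by $a$. Order monomials lexicographically, starting from the largest variable. This is a well-order, and it is preserved by strictly increasing maps $\Omega\to\Omega$. For a field $F$ and a symmetric ideal $I$ of $R_F$, let $\ini(I)$ be the set of leading monomials of $I$. It is unchanged by field extension, and $I\subsetneq I'$ implies $\ini(I)\subsetneq\ini(I')$. It is closed under taking multiples and under strictly increasing maps. Sets of monomials with these two closure properties satisfy the ascending chain condition \cite[Theorem 3.1]{HS}.

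\begin{proposition}\label{shift}
Suppose that $M$ is a nonzero symmetric module. Then there exist $U$ and an element of $M$, fixed by $G_U$, whose annihilator in $R$ is an integral $U$-ideal.
\end{proposition}

\begin{proof}
Consider the pairs $(U,v)$ such that $v\in M$ is fixed by $G_U$ and $P=\Ann_{R(U)}(v)$ is a prime ideal. Such pairs exist, because $R(U)$ is Noetherian. Let $F$ be the fraction field of $R(U)/P$, and let $I(U,v)$ be the extension of $\Ann_R(v)$ to $F[x_{a,i}\mid i\notin U]$. Its preimage in $R$ is
\[
\fq=\{f\in R\mid sfv=0\mbox{ for some }s\in R(U)\setminus P\},
\]
which is a proper $U$-ideal. Membership in $I(U,v)$ is invariant under injective relabeling of the columns outside $U$. So we may regard $I(U,v)$ as a symmetric ideal of $R_F$, using any bijection $\Omega\setminus U\to\Omega$. Choose $(U,v)$ with $\ini(I(U,v))$ maximal.

We claim that $\fq$ is integral. Suppose that $f,g\notin\fq$ are $U$-disjoint and $fg\in\fq$. Multiplying $f$ by an element of $R(U)\setminus P$, we may assume that $fgv=0$. Let $U'$ be the union of $U$ and the columns of $g$. The $R(U')$-module $R(U')gv$ is killed by $P$, and it remains nonzero when $R(U)\setminus P$ is inverted. Hence it contains an element $v'$ whose annihilator in $R(U')$ is a prime $P'$ with $P'\cap R(U)=P$. The fraction field $F'$ of $R(U')/P'$ is an extension of $F$.

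The element $v'$ is killed by $\Ann_R(v)$ and by $f$, and $f$ involves no column of $U'\setminus U$. Clearing denominators, we see that $I(U',v')$ contains every element of $I(U,v)$ which avoids the columns of $U'$. It also contains the image of $f$, which is not in $I(U,v)$. As symmetric ideals of $R_{F'}$, we thus have $F'\otimes_FI(U,v)\subsetneq I(U',v')$. This contradicts maximality and proves the claim.

By Lemma \ref{noetherian}, $\fq$ is a finitely generated $U$-ideal. So $s\fq v=0$ for some $s\in R(U)\setminus P$, and then $\Ann_R(sv)=\fq$.
\end{proof}

\section{Structure of integral ideals}\label{integral section}

In this section $k$ is an arbitrary commutative ring; we shall need the results for valuation rings. The set $U$ is fixed.

\subsection{Torsion-free modules}
Let $\fq$ be an integral $U$-ideal and $D=R/\fq$. Let $\mathcal{F}$ be the set of nonzero $G_U$-stable ideals of $D$. It is closed under products. We call a $D$-module \emph{torsion-free} if no nonzero element is killed by a member of $\mathcal{F}$. For example, $D$ is torsion-free.

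\begin{lemma}\label{pigeonhole}
Suppose that $N$ is a torsion-free $U$-module over $D$. Let $W$ and $W'$ be disjoint finite subsets of $\Omega\setminus U$. If $0\neq t\in N$ is fixed by $G_{U\cup W}$ and $g\in R(U\cup W')\setminus\fq$, then $gt\neq0$.
\end{lemma}

\begin{proof}
Suppose that $gt=0$. Applying $G_{U\cup W}$, we find that $\sigma(g)t=0$ for every $\sigma\in G_U$ with $\sigma W'\cap W=\emptyset$. Choose $|W|+1$ translates of $W'$ which are pairwise disjoint, and let $g^*$ be the product of the corresponding translates of $g$. Then $g^*\notin\fq$. Each translate of $g^*$ has a factor avoiding $W$, and so kills $t$. Hence a member of $\mathcal{F}$ kills $t$, a contradiction.
\end{proof}

For a torsion-free $U$-module $N$ over $D$, put
\[
\widehat{N}=\varinjlim_{\fb\in\mathcal{F}}\Hom_R(\fb,N),
\]
where $\Hom_R$ denotes all $R$-linear maps. The group $G_U$ acts by conjugation. The transition maps are injective: if $\theta:\fb\to N$ vanishes on $\fb'\subset\fb$, then $\fb'$ kills $\theta(\fb)$. In particular $N\subset\widehat{N}$.

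For $\varphi:\fb\to D$ and $\theta:\fb'\to N$, the composite $\theta\circ\varphi$ is defined on $\fb\fb'$, and it sends $bb'$ to $\varphi(b)\theta(b')$. This makes $\widehat{D}$ a commutative ring and $\widehat{N}$ a $\widehat{D}$-module. For $b'\in\fb'$, one has $b'\cdot\theta=\theta(b')$ in $\widehat{N}$. So if $\fb\in\mathcal{F}$ kills $\theta$, then $\theta$ vanishes on $\fb\fb'$. Thus $\widehat{N}$ is torsion-free.

Let $K$ be the ring of $G_U$-invariants in $\widehat{D}$. Its elements are represented by equivariant maps $\varphi:\fb\to D$. If $\varphi\neq0$, then $\varphi(\fb)$ belongs to $\mathcal{F}$. It kills $\Ker\varphi$, since $\varphi(b)b'=b\varphi(b')$. So $\varphi$ is injective, and its inverse is defined on $\varphi(\fb)$. Therefore \emph{$K$ is a field}. The span $KN\subset\widehat{N}$ is a torsion-free $U$-module over $R_K$, and $R_K$ acts on it through $\widehat{D}$.

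\subsection{The configuration of an integral ideal}
We keep the notation above. The image of $R(U)$ in $\widehat{D}$ lies in $K$. Let $p(u)\in K^c$ be the image of $(x_{1,u},\ldots,x_{c,u})$. Let $J$ be the kernel of the map $B_K\to\widehat{D}$, $b\mapsto b(i)$, which is independent of $i\notin U$. Put $z=(K,J,p)$ and $A=B_K/J$.

\begin{lemma}\label{determinant}
Suppose that the monomials $b_1,\ldots,b_s\in B$ are linearly independent in $A$, and $i_1,\ldots,i_s\notin U$ are distinct. Then $\det(b_l(i_t))$ is nonzero in $D$.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. For a tuple $I$ of $s-1$ distinct elements of $\Omega\setminus U$, let $\delta(I)\in D$ be the determinant of $b_1,\ldots,b_{s-1}$ evaluated at $I$. It is nonzero by induction. For $l<s$, let $\delta_l(I)$ be the same determinant with $b_l$ replaced by $b_s$.

Suppose that the $s\times s$ determinant vanishes. Expanding it gives
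\begin{equation}\label{cramer}
\delta(I)\,b_s(i)=\sum_{l<s}\delta_l(I)\,b_l(i)\qquad\mbox{for } i\notin U\cup I.
\end{equation}
Let $I'$ be disjoint from $I$. Multiply the entries $b_s(i)$ of the determinant $\delta_l(I')$ by $\delta(I)$, and substitute (\ref{cramer}). This gives
\begin{equation}\label{central}
\delta(I)\,\delta_l(I')=\delta_l(I)\,\delta(I').
\end{equation}

Let $\fb\in\mathcal{F}$ be the ideal generated by all the $\delta(I)$. Suppose that $\sum_Ir_I\delta(I)=0$ with $r_I\in D$. Choose $I'$ avoiding all columns used in this relation. By (\ref{central}), $\delta(I')$ kills $\sum_Ir_I\delta_l(I)$, so this sum is zero by Lemma \ref{pigeonhole}. Hence $\delta(I)\mapsto\delta_l(I)$ defines an equivariant map $\fb\to D$, and so an element $\lambda_l\in K$.

Now (\ref{cramer}) says that $\delta(I)$ kills $b_s(i)-\sum_l\lambda_lb_l(i)\in KD$. By Lemma \ref{pigeonhole} this element is zero, contrary to linear independence.
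\end{proof}

\begin{proposition}\label{existence}
The kernel of $R_K\to\widehat{D}$ is $\fm_z$. Consequently $\fq=\fq_z$, and $\fm_z$ kills $KN$ for every torsion-free $U$-module $N$ over $D$.
\end{proposition}

\begin{proof}
By construction, the map factors through a homomorphism $\mu:A^{\otimes(\Omega\setminus U)}\to\widehat{D}$. We show by induction on $|W|$ that $\mu$ is injective on $A^{\otimes W}$ for each finite $W\subset\Omega\setminus U$. This is clear for $W=\emptyset$.

Let $W=W'\sqcup\{i\}$. Write an element of the kernel as $\sum_{l=1}^sd_l\otimes b_l$, where $d_l\in A^{\otimes W'}$ and the $b_l$ are monomials which are linearly independent in $A$. Applying transpositions, we get
\[
\sum_l\mu(d_l)\,b_l(j)=0\qquad\mbox{for all } j\notin U\cup W'.
\]
Take $s$ distinct such columns $j_1,\ldots,j_s$. Then $\det(b_l(j_t))$ kills each $\mu(d_l)$. Lemmas \ref{determinant} and \ref{pigeonhole} give $\mu(d_l)=0$, so $d_l=0$ by induction.
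\end{proof}

\begin{proposition}\label{uniqueness}
Suppose that $z'=(K',J',p')$ is a configuration with marks $U$ and $\fq_{z'}=\fq$. Then $z'$ is obtained from $z$ by a field extension $K\to K'$. Hence two configurations with marks $U$ which define the same ideal $\fq$ become equal over a common extension field.
\end{proposition}

\begin{proof}
Put $A'=B_{K'}/J'$, and regard $D$ as a subring of $A'^{\otimes(\Omega\setminus U)}$. Let $\varphi:\fb\to D$ be equivariant, and let $g,g'\in\fb$ be nonzero. Translate $g'$ so that $g'$ and $\varphi(g')$ use no column outside $U$ which is used by $g$ or $\varphi(g)$. The identity $\varphi(g)g'=g\varphi(g')$ is then an equality of decomposable tensors. So $\varphi(g)=\lambda g$ and $\varphi(g')=\lambda g'$ for a unique $\lambda\in K'$. It follows that $\varphi$ is multiplication by $\lambda$ on all of $\fb$. This defines a $k$-algebra homomorphism $K\to K'$ which takes $p$ to $p'$.

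Let $b=\sum_l\lambda_lb_l\in J$, where the $b_l$ are monomials, and represent each $\lambda_l$ by $\varphi_l:\fb\to D$. For $0\neq g\in\fb$ and $i\notin U$, one has $\sum_l\varphi_l(g)b_l(i)=0$ in $D$. Taking $i$ outside the columns of $g$, we see that $b$ maps to zero in $A'$. So $JB_{K'}\subset J'$. By Lemma \ref{determinant}, a basis of $A$ consisting of monomials remains linearly independent in $A'$. Hence $J'=JB_{K'}$.
\end{proof}

\subsection{Containments of integral ideals}
We now let $K$, $J$ and $A$ come from an arbitrary configuration.

\begin{proposition}\label{valuation}
Suppose that $y=(K,J,r)$ and $z'=(K',J',p')$ are configurations with the same marks $U$. Then $\fq_y\subset\fq_{z'}$ if and only if, after extending $K'$, there are a valuation ring $O$ of $K$ containing the image of $k$ and a $k$-algebra homomorphism $\rho:O\to K'$ such that
\[
r(U)\subset O^c,\qquad\rho\circ r=p',\qquad\rho(J\cap B_O)\subset J'.
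\]
\end{proposition}

\begin{proof}
Suppose that $O$ and $\rho$ exist. The $O$-module $A_O=B_O/(J\cap B_O)$ is torsion-free in the ordinary sense, hence flat. So its tensor powers over $O$ embed in those of $A$. On $R$, both $\ev_y$ and $\ev_{z'}$ factor through the tensor product of copies of $A_O$ indexed by $\Omega\setminus U$. Therefore $\fq_y\subset\fq_{z'}$.

Conversely, suppose that $\fq_y\subset\fq'$, where $\fq'=\fq_{z'}$. Let $O$ be a subring of $K$ containing $\ev_y(R(U))$. Write $\fn_O$ for the ideal of $\ev_y(R_O)$ generated by $\ev_y(\fq')$, and put
\[
\Sigma_O=\ev_y(R\setminus\fq')+\fn_O.
\]
This set is $G_U$-stable. Since $\fq'$ is integral, for $g,g'\in\Sigma_O$ some translate of $g'$ has its product with $g$ in $\Sigma_O$. Call $O$ \emph{admissible} if $0\notin\Sigma_O$. The ring $\ev_y(R(U))$ is admissible, because $\fq_y\subset\fq'$. By Zorn's lemma there is a maximal admissible ring $O$.

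We claim that $O$ is a valuation ring of $K$. If not, there is $t\in K^\times$ such that neither $O[t]$ nor $O[t^{-1}]$ is admissible. We then have relations
\[
g=\sum_{i=1}^nq_it^i,\qquad g'=\sum_{j=1}^{n'}q'_jt^{-j},\qquad g,g'\in\Sigma_O,\quad q_i,q'_j\in\fn_O.
\]
Choose them with $n+n'$ minimal. Both $n$ and $n'$ are positive, since $O$ is admissible. By symmetry assume that $n\geqslant n'$. Translating the second relation, we may assume that $gg'\in\Sigma_O$. Now
\[
gg'=\sum_{i=1}^{n-1}g'q_it^i+\sum_{j=1}^{n'}q_nq'_jt^{n-j}.
\]
Moving the constant term, if any, to the left gives a relation of the first kind with smaller $n$. This proves the claim.

By admissibility, the $U$-ideal $\fq'R_O+\Ker(\ev_y|_{R_O})$ of $R_O$ has preimage $\fq'$ in $R$. Enlarge it to a $U$-ideal $\fq''$ which is maximal among those with preimage $\fq'$. Then $\fq''$ is integral. Indeed, suppose that $f,f'\notin\fq''$ are $U$-disjoint and $ff'\in\fq''$. By maximality there are $s,s'\in R\setminus\fq'$ which, modulo $\fq''$, are $R_O$-linear combinations of translates of $f$ and of $f'$ respectively. Translate $s'$ and its expression so that they share no column outside $U$ with $s$ and its expression. Then $ss'\notin\fq'$, while the image of $ss'$ lies in $\fq''$. This is a cont: the two conditions are incompatible.

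Apply Proposition \ref{existence} to $\fq''$, with $O$ in place of $k$. We get a configuration $w=(L,J'',r'')$ defining $\fq''$, where $L$ comes with a homomorphism $\rho:O\to L$. The ideal $\fq''$ contains $x_{a,u}-r(u)_a$ for $u\in U$, and $b(i)$ for $b\in J\cap B_O$ and $i\notin U$. Hence $\rho\circ r=r''$ and $\rho(J\cap B_O)\subset J''$. Regarded as a configuration over $k$, $w$ defines $\fq'$. By Proposition \ref{uniqueness}, $w$ and $z'$ agree over a common extension of $L$ and $K'$.
\end{proof}

\section{Structure of prime modules and prime ideals}\label{main proofs}

From now on $k$ is Noetherian again.

\subsection{Proof of Theorem \ref{embedding}}

\begin{proof}[Proof of Theorem \ref{embedding}]
By Proposition \ref{shift}, there is an element $v\in R/\fp$, fixed by some $G_U$, whose annihilator $\fq$ is an integral $U$-ideal. By Proposition \ref{existence}, $\fq=\fq_z$ for the configuration $z=(K,J,p)$ constructed there. Since $\fp\subset\fq$, we have $\fp\subset\fp_z$. The ideal $\fp_z$ kills the nonzero symmetric ideal of $R/\fp$ generated by $v$. Since $\fp$ is $G$-prime, it follows that $\fp_z=\fp$.

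Multiplication by $v$ is an endomorphism of the $U$-module $\s_U(T)$, and its image $vT$ is killed by $\fq$. Let $T_0$ be the submodule of $vT$ consisting of the elements killed by some $U$-ideal not contained in $\fq$. By Lemmas \ref{coinduction}(iii) and \ref{noetherian}, $T_0$ is finitely generated. So it is killed by a single $U$-ideal $\fb\not\subset\fq$. The quotient $N=vT/T_0$ is then torsion-free over $R/\fq$.

Put $V=KN$. By Proposition \ref{existence}, $\fm_zV=0$. Consider the composite
\[
\s_U(T)\xrightarrow{\ v\ }vT\longrightarrow N\subset V,
\]
and let $T'$ be the kernel of its adjoint $T\to\q_U(V)$. By Lemma \ref{coinduction}(i), $vT'\subset T_0$, so $\fb v$ kills $T'$. But $\fb v$ is nonzero in $R/\fp$, because $\fb\not\subset\Ann_R(v)$. Hence the annihilator of $T'$ is larger than $\fp$. Since $T$ is prime, $T'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{containment}}

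\begin{proof}[Proof of Theorem \ref{containment}]
Suppose that $z'$ is a specialization of $z$, and use the notation of Definition \ref{def specialization}. Let $U_1\subset U'$ be the domain of $\pi$. Put $z_1=(K,J,p\circ\pi)$ and $z_0=(K',J_0,p'|_{U_1})$. Lemma \ref{configurations} gives $\fp_z\subset\fq_{z_1}$, and Proposition \ref{valuation} gives $\fq_{z_1}\subset\fq_{z_0}$. Moreover $\fm_{z_0}\subset\fm_{z'}$, since $J_0\subset J'$ and $p'(U'\setminus U_1)\subset Z(J_0)$. So $\fp_z\subset\fq_{z'}$, and hence $\fp_z\subset\fp_{z'}$.

Conversely, suppose that $\fp_z\subset\fq_{z'}$. For each injection $\pi$ from a subset $U_\pi$ of $U'$ to $U$, let $z_\pi=(K,J,p\circ\pi)$. There are finitely many such $\pi$, and each $\fq_{z_\pi}$ is a $U'$-ideal.

We claim that $\fq_{z_\pi}\subset\fq_{z'}$ for some $\pi$. If not, choose $f_\pi\in\fq_{z_\pi}\setminus\fq_{z'}$ for each $\pi$. Take $|U|+1$ translates of each $f_\pi$ under $G_{U'}$, all pairwise $U'$-disjoint, and let $f$ be their product. Then $f\notin\fq_{z'}$. On the other hand, $\fp_z$ is the intersection of the ideals $\fq_{\iota z}$, where $\iota z$ is $z$ with its marks moved by an injection $\iota:U\to\Omega$. Given $\iota$, let $\pi$ be the restriction of $\iota^{-1}$ to $U'\cap\iota(U)$. One of the chosen translates of $f_\pi$ avoids $\iota(U)\setminus U'$, and it lies in $\fq_{\iota z}$. Hence $f\in\fp_z$. This contradiction proves the claim.

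Fix such a $\pi$, and put $W=U'\setminus U_\pi$ and $C=A^{\otimes W}$. Let $P$ be a prime ideal of $C$, with residue field $K_P$. Define a configuration $y_P=(K_P,JB_{K_P},r)$ with marks $U'$ as follows. On $U_\pi$, let $r=p\circ\pi$. For $u\in W$, let $r(u)$ be the image of $(x_{1,u},\ldots,x_{c,u})$, which is a point of $Z(JB_{K_P})$. Then $\fq_{y_P}$ is the preimage in $R$ of
\[
P\otimes_KA^{\otimes(\Omega\setminus U')}\subset A^{\otimes(\Omega\setminus U_\pi)}.
\]
Since $C$ is Noetherian, some finite product of its primes is zero. So a finite product of ideals $\fq_{y_P}$ lies in $\fq_{z_\pi}$, and hence in $\fq_{z'}$. Therefore $\fq_{y_P}\subset\fq_{z'}$ for some $P$.

Proposition \ref{valuation} now gives $O$ and $\rho$ with $J_0\subset J'$ and $\rho\circ r=p'$. For $u\in W$, the point $p'(u)=\rho(r(u))$ lies in $Z(J_0)$. So a restriction of $\pi$ satisfies condition (b).
\end{proof}

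\subsection{Proof of Theorem \ref{classification}}

\begin{proof}[Proof of Theorem \ref{classification}]
The map is well defined by Lemma \ref{configurations}(i). If $\fp$ is $G$-prime, then $R/\fp$ is a prime module, so $\fp=\fp_z$ for some $z$ by Theorem \ref{embedding}. By Lemma \ref{configurations}(ii), we may take $z$ irredundant. It remains to show that irredundant configurations $z$ and $z'$ with $\fp_z=\fp_{z'}$ are equivalent. Put $A'=B_{K'}/J'$.

Let $b_1,\ldots,b_s$ be monomials of $B$. For $n>|U|$, consider a product of $n$ copies of $\det(b_l(i_t))$ on pairwise disjoint sets of columns. If the $b_l$ are dependent in $A$, this product lies in $\fp_z$, since for any position of the marks one factor avoids them. If they are independent, the product is not in $\fp_z$, as one sees by placing all factors outside $U$. Hence the same sets of monomials are independent in $A$ and in $A'$.

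By Theorem \ref{containment}, $z'$ is a specialization of $z$. A linear relation among monomials in $A$ can be scaled to have its coefficients in $O$, with one coefficient equal to $1$. So monomials which are dependent in $A$ are dependent in $B_{K'}/J_0$. Thus monomials which are independent in $B_{K'}/J_0$ are independent in its quotient $A'$. Applying this to a basis of monomials gives $J_0=J'$.

Since $z'$ is irredundant, the injection $\pi$ is defined on all of $U'$. By symmetry $|U|=|U'|$, so $\pi$ is a bijection. Relabel the marks so that $U=U'$. Proposition \ref{valuation} gives $\fq_z\subset\tau\fq_{z'}$ for some permutation $\tau$ of $U$, and similarly $\fq_{z'}\subset\tau'\fq_z$. Then $\fq_z\subset\tau\fq_{z'}\subset\tau\tau'\fq_z$. As $\tau\tau'$ has finite order, these inclusions are equalities. By Proposition \ref{uniqueness}, $z$ and $z'$ are equivalent.
\end{proof}

\section{Applications of coinduction}\label{applications}

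\subsection{Injective hulls}

\begin{lemma}\label{one column}
Suppose that $\Lambda$ is a Noetherian $k$-algebra. Let $\fm$ be an ideal of $R_\Lambda$ generated by finitely many elements of $\Lambda\otimes_kR(U)$, together with $b_1(i),\ldots,b_e(i)$ for all $i\notin U$, where $b_1,\ldots,b_e\in B_\Lambda$. If $V$ is a $U$-module over $R_\Lambda$ with $\fm V=0$, then its injective hull $E$ among $U$-modules over $R_\Lambda$ is $\fm$-torsion.
\end{lemma}

\begin{proof}
The Rees algebra $\bigoplus_n\fm^n$ is an equivariant quotient of a polynomial ring with $c+e$ rows and columns $\Omega\setminus U$, over a finitely generated $\Lambda$-algebra. Let $M\subset E$ be finitely generated. By Lemma \ref{noetherian}, $\bigoplus_n\fm^nM$ is a Noetherian equivariant module over the Rees algebra. So its submodule $\bigoplus_n(\fm^nM\cap V)$ is generated in degrees at most some $n_0$. For $n>n_0$ we get $\fm^nM\cap V\subset\fm V=0$. Since $V$ is essential in $E$, it follows that $\fm^nM=0$.
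\end{proof}

\begin{proposition}\label{torsion injective}
Suppose that $T$ is a finitely generated prime symmetric module with annihilator $\fp$. Then $T$ embeds in a $\fp$-torsion injective symmetric module.
\end{proposition}

\begin{proof}
Take $z=(K,J,p)$ and $V$ as in Theorem \ref{embedding}. Replace $K$ by the subfield generated by the image of $k$, the coordinates of the points $p(u)$, and the coefficients of a finite generating set of $J$. This does not change $\fp_z$, and we still have $\fm_zV=0$.

Now $K$ is the residue field of a localization $\Lambda$ of a polynomial ring $k[t_1,\ldots,t_n]$ at a prime ideal. The ring $\Lambda$ is Noetherian and flat over $k$. Let $\fm$ be the preimage of $\fm_z$ in $R_\Lambda$. It has generators of the form required in Lemma \ref{one column}, and it contains the image of $\fp$. Hence the injective hull $E$ of $V$ over $R_\Lambda$ is $\fp$-torsion.

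Restriction of scalars from $R_\Lambda$ to $R$ is right adjoint to the exact functor $\Lambda\otimes_k-$. So $E$ is also injective as a $U$-module over $R$. By Lemma \ref{coinduction}, $\q_U(E)$ is injective and $\fp$-torsion, and $T\subset\q_U(V)\subset\q_U(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{injectives}]
(i) Let $E$ be an indecomposable injective. By Lemma \ref{associated}, it has a finitely generated prime submodule $T$, say with annihilator $\fp$. Any two nonzero submodules of $E$ intersect nontrivially. So $\fp$ is the only associated prime, and $E$ is the injective hull of $T$. Hence $E$ embeds in the module given by Proposition \ref{torsion injective}.

(ii) Let $M$ be $\fa$-torsion, and write its injective hull as a direct sum of indecomposable injectives. Each summand $E$ meets $M$ nontrivially, so $E\cap M$ contains a finitely generated prime submodule. The annihilator $\fp$ of this submodule contains a power of $\fa$, and therefore contains $\fa$. By (i), $E$ is $\fa$-torsion.
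\end{proof}

\subsection{Proofs of Corollaries \ref{artin rees} and \ref{lasker}}

\begin{proof}[Proof of Corollary \ref{artin rees}]
Let $E$ be the injective hull of $N/\fa^nN$, and extend the map $N\to E$ to $M$. The image of $M$ is finitely generated, and it is $\fa$-torsion by Theorem \ref{injectives}. So it is killed by some $\fa^{n'}$. Then $\fa^{n'}M\cap N$ lies in the kernel of $N\to E$, which is $\fa^nN$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lasker}]
We may assume that $N=0$. Since $M$ is Noetherian, $0=N_1\cap\cdots\cap N_s$, where each $N_j$ is proper and is not an intersection of two larger submodules. Every nonzero submodule of $M/N_j$ is then essential. If $\fa$ kills such a submodule, then $M/N_j$ is $\fa$-torsion by Theorem \ref{injectives}(ii), and so is killed by a power of $\fa$. Thus $N_j$ is primary.

Now let $0=N_1\cap\cdots\cap N_s$ be any primary decomposition from which no term can be omitted. If $\fp$ and $\fp'$ are associated primes of $M/N_j$, then each contains a power of the other. So $M/N_j$ has exactly one associated prime $\fp_j$. The nonzero submodule $\bigcap_{l\neq j}N_l$ of $M$ embeds in $M/N_j$, so $\fp_j$ is associated to $M$.

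Conversely, let $T\subset M$ be prime, and let $j$ be least with $T\cap N_1\cap\cdots\cap N_j=0$. Then the nonzero module $T\cap N_1\cap\cdots\cap N_{j-1}$ embeds in $M/N_j$. So the annihilator of $T$ is $\fp_j$.
\end{proof}

\subsection{Proof of Corollary \ref{nullstellensatz}}

\begin{proof}[Proof of Corollary \ref{nullstellensatz}]
The condition is necessary because each $\fp_z$ is $G$-prime. Suppose that $\fa$ contains no power of $\fb$. A symmetric ideal which is maximal among those containing $\fa$ and no power of $\fb$ is $G$-prime. So by Theorem \ref{classification}, there are a configuration $z=(K,J,p)$ and an element $f\in\fb$ with $\fa\subset\fq_z$ and $\ev_z(f)\neq0$.

Let $S\subset K$ be a finitely generated $k$-algebra containing the coordinates of the points $p(u)$ and the coefficients of a finite generating set of $J$. Let $A_S$ be the quotient of $B_S$ by these generators. By generic freeness, after inverting an element of $S$ we may assume that $A_S$ is free over $S$. Its tensor powers over $S$ are then free, and they embed in those of $A$. Specialize at a maximal ideal of $S$ at which some coordinate of the image of $f$ does not vanish. This gives a configuration $z_1=(k,J_1,p_1)$ with $\fq_z\subset\fq_{z_1}$ and $\ev_{z_1}(f)\neq0$.

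The element $\ev_{z_1}(f)$ lies in a tensor power of a finite dimensional subspace $H$ of $B/J_1$, and we may assume that $1\in H$. By Krull's intersection theorem, the ideals of finite codimension in $B/J_1$ have zero intersection. So one of them, say $J_2/J_1$, meets $H$ trivially. The configuration $z_2=(k,J_2,p_1)$ satisfies $\fa\subset\fp_{z_2}$ and $f\notin\fp_{z_2}$.
\end{proof}

\end{document}
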